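\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cN}{\mathcal N}\newcommand{\cR}{\mathcal R}
\newcommand{\ve}{\varepsilon}\newcommand{\vt}{\vartheta}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\artanh}{artanh}\DeclareMathOperator{\sign}{sign}

\begin{document}
\title{The critical electric field for bound states of the Kronig--Penney model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study $H=-\frac{d^2}{dx^2}-Fx+\lambda\sum_{k\in\Z}\delta(x-k)$ in $L^2(\R)$, where $F>0$ and $\lambda\ne0$ is real. We prove that $F=\lambda^2/2$ is the critical field for the existence of bound states. For every $\lambda$ and almost every $F>\lambda^2/2$ the spectrum is purely singular continuous. Every open part of the region $F<\lambda^2/2$ contains a set of pairs $(F,\lambda)$ of positive measure for which $H$ has a ladder of eigenvalues, with eigenfunctions of size $x^{-1/4-\lambda^2/(8F)+o(1)}$.
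\end{abstract}

\section{Introduction and main results}

Let $F>0$ and $\lambda\in\R\setminus\{0\}$. The Kronig--Penney model in a constant electric field is the self-adjoint operator
\[
H=-\frac{d^2}{dx^2}-Fx+\lambda\sum_{k\in\Z}\delta(x-k)\qquad\text{in }L^2(\R).
\]
A unit translation shifts $H$ by $F$, so its eigenvalues, if there are any, form ladders $E+F\Z$. Berezhkovskii and Ovchinnikov \cite{BO} predicted localization for all $F$ and $\lambda$. Ao \cite{Ao} argued that, away from resonant fields, the answer depends on the size of $F/\lambda^2$. We show that there is such a threshold and find its value.

The $\delta$-comb is a borderline case. More regular periodic potentials leave the absolutely continuous spectrum equal to $\R$ \cite{P1}, while a $\delta'$-comb destroys it \cite{AEL}; see \cite{P2} for further singular examples. For $H$ itself, Frank and Larson \cite{FL} confirmed a prediction of Buslaev \cite{Bu}: if $F\in\pi^2\mathbb Q$, the spectrum is absolutely continuous off a discrete set. They left the other fields open, and we are not aware of a published result on the spectral type for any of them. Sharpening \cite{DSS}, they also found a transition at $F=\lambda^2/2$ when the couplings are replaced by independent centred random variables of variance $\lambda^2$. Our theorem concerns the periodic comb, with no randomness and no auxiliary parameter.

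\begin{theorem}\label{T1}
i) Let $\lambda\ne0$. For almost every $F>\lambda^2/2$ the operator $H$ has no eigenvalues, and its spectrum is purely singular continuous.

ii) Every nonempty open subset of $\{(F,\lambda):0<F<\lambda^2/2\}$ contains a set of positive planar measure on which $H$ has a ladder of eigenvalues. The corresponding real eigenfunctions satisfy
\begin{equation}\label{decay}
\big(y(x)^2+x^{-1}y'(x)^2\big)^{1/2}=x^{-\frac14-\frac{\lambda^2}{8F}+o(1)},\qquad x\to+\infty .
\end{equation}
\end{theorem}

\noindent{\it Remark.} Thus the essential closure of the set of parameters with bound states is exactly $\{F\le\lambda^2/2\}$, and the prediction of \cite{BO} is false. We do not prove that the set in ii) has full measure, or that the eigenfunctions are complete. Completeness does hold after a typical change of one coupling.

\begin{proposition}\label{P1}
Let $\lambda\neq0$. For almost every $F>0$ the operators $H+\alpha\delta(x)$, $\alpha\in\R$, have no absolutely continuous spectrum. For almost every $F<\lambda^2/2$ their spectrum is pure point for almost every $\alpha$.
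\end{proposition}

We pass to the Airy representation and sum by parts. This resembles the device of Klein, Korotyaev and Pokrovski \cite{KKP}, who integrate by parts against a bounded primitive of the perturbation. The comb minus its mean has such a primitive. Only the points where the momentum is a multiple of $\pi$ survive the summation, and they produce a Szeg\H o recursion with cubic phases. We then use analyticity in $1/F$, in the spirit of Herman \cite{He}, as a substitute for independence.

Section 2 describes the recursion. In Section 3 we find its growth rate along monotone surfaces in the parameter space. Section 4 excludes eigenvalues above the critical field. In Section 5 we construct trapped states for $F$ near $\pi^2\mathbb Q$, and in Section 6 we turn them into eigenfunctions and finish the proofs. The lemmas of Section 2 are proved in the Appendix.

\section{Preliminaries: changes of variables}

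A solution means a continuous function satisfying
\begin{equation}\label{eq}
-y''-Fxy=Ey\ \text{ on }\R\setminus\Z,\qquad y'(k+0)-y'(k-0)=\lambda y(k),\quad k\in\Z .
\end{equation}
This equation is limit point at $\pm\infty$ \cite{SS}, so compactly supported elements of the domain form a core for $H$. The operator on a left half-line is semibounded and has compact resolvent. For each real $E$ there is a real solution $y_-\in L^2(\R_-)$ \cite[Section 2]{FL}. By analytic perturbation theory its direction depends smoothly on $(F,\lambda,E)$.

We use the coordinates $(\beta,\lambda,\tau)$, where
\[
\beta=\frac{\pi^2}{3F},\qquad \tau=\frac{\lambda-E}{F},\qquad\text{and we put}\quad \kappa=\frac{\lambda^2}{2F}.
\]
The critical field corresponds to $\kappa=1$. We take $\lambda>0$; for $\lambda<0$ one uses $|\lambda|$ as the coordinate and nothing else changes. The parameters range over a fixed compact set. Unless we say otherwise, the constants $c,C>0$ depend only on that set.

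Let $e(s)=e^{2\pi is}$ and
\[
\phi_l=\beta l^3+\tau l,\qquad s_l=3l^2+3l+1,\qquad z_l=e(\phi_{l+1}-\phi_l)=e(\tau+s_l\beta).
\]
For $t$ in a compact subset of $(0,\infty)$ and large $l$ define
\[
a_l=t\,l^{-1/2},\qquad\rho_l=(1-a_l^2)^{1/2},\qquad
M_l=\frac1{\rho_l}\begin{pmatrix}z_l&z_la_l\\a_l&1\end{pmatrix}.
\]
We write $M_{n,m}=M_{m-1}\cdots M_n$, and similarly for other products. A $2\times2$ matrix with $|\det|=1$ has the same norm as its inverse.

\begin{lemma}\label{red}
Let $k_l=\pi^2(l-\frac12)^2/F+O(1)$ be integers, $x_l=k_l-\frac12$ and $I_l=(x_l,x_{l+1})$. For $l\ge l_0$ there are linear bijections $(y(x_l),y'(x_l))\mapsto c_l=(P_l,Q_l)^\top$ such that every solution has the following properties.
\begin{enumerate}
\item $c_{l+1}=T_lc_l$, where $|\det T_l|=1$ and $T_l=M_l+O(l^{-9/8})$ with $t=\sqrt\kappa$.
\item $l|y(x)|^2+l^{-1}|y'(x)|^2\asymp|c_l|^2\asymp\int_{I_l}|y|^2$ for $x\in I_l$.
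\item If $y$ is real, then $P_l=e(\phi_l)\overline{Q_l}$.
\end{enumerate}
For fixed $k_l$ the bijection is smooth in the parameters. It, its inverse and its first derivatives are $O(l^C)$.
\end{lemma}

A reduction of this type is due to \cite{Bu,P2,FL}. The remainder in the phase obtained in \cite{FL} is $O(l^{-3/4})$. We need a summable one, which is anticipated in a remark there.

If $c_{l+1}=M_lc_l$ and $w_l=P_l/Q_l$, then
\begin{equation}\label{rec}
w_{l+1}=z_l\,\frac{w_l+a_l}{1+a_lw_l},\qquad Q_{l+1}=\rho_l^{-1}(1+a_lw_l)Q_l .
\end{equation}
For $n<m$ put
\[
\mu=-\sum_{l=n}^{m-1}\log\rho_l=\frac{t^2}2\log\frac mn+O(n^{-1}).
\]
Run \eqref{rec} from $w_n=0$, $Q_n=1$, with each $z_l$ replaced by $e^{-1/m}z_l$. Denote the resulting value of $\log|Q_m|$ by $u=u(t;\beta,\tau)$.

\begin{lemma}\label{damp}
\begin{enumerate}
\item $u\ge0$, and $u-\mu$ is the real part of an absolutely convergent power series in $z_n,\dots,z_{m-1}$ without constant term. Also, $u$ differs by at most $\log2$ from a Poisson average in $\tau$ of $\log\|M_{n,m}\|$.
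\item $\sum_{l=n}^m\|M_{n,l}\|^2\le Cm\,e^{3u}$.
\item If $\|M_l'-M_l\|\le\ve/m$ for $n\le l<m$, then $\log\|M'_{n,m}\|\le(1+C\ve)(u+2)$ with an absolute constant $C$.
\end{enumerate}
\end{lemma}

\section{Analysis of the discrete equation}

Let $\cI,\cJ$ be intervals of length at most $1$, and let $Y\ge1$. We call a Borel function $\lambda_*$ on $\cI\times\cJ$ {\it admissible} if
\[
\lambda_*(\beta',\tau')\le\lambda_*(\beta,\tau)\qquad\text{whenever}\quad\tau'\le\tau-Y|\beta-\beta'|^{1/3}.
\]
Constants are admissible. The next theorem is proved after two lemmas.

\begin{theorem}\label{T3}
For every small $\eta>0$ there is $C_\eta$ with the following property. Let $\lambda_*$ be admissible and $N\ge(2Y/(|\cI||\cJ|))^{C_\eta}$. For $(\beta,\tau)$ outside a set of measure $C_\eta|\cI||\cJ|/\log N$, equation \eqref{eq} with $\lambda=\lambda_*(\beta,\tau)$ has a real solution $y_+$ such that
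\begin{equation}\label{LLN}
\Big|\log\frac{|c_l|}{|c_N|}+\frac\kappa2\log\frac lN\Big|\le C\eta\log l,\qquad l\ge N .
\end{equation}
Here $C$ does not depend on $\eta$. In particular, for almost every $(\beta,\tau)$ there is a real solution satisfying \eqref{decay}.
\end{theorem}

Let $\cF_n(\beta)=\sin^2(\pi n\beta)/(\pi^2n\beta^2)$, and let $\cF^\circ_h\le h$ be the Fej\'er kernel on $\R/\Z$. For an arbitrary centre $(\beta_0,\tau_0)$ put
\[
\E f=\int_\R\int_0^1f(\beta,\tau)\,\cF_n(\beta-\beta_0)\,\cF_h^\circ(\tau-\tau_0)\,d\tau\,d\beta .
\]
Then $\E1=1$, and $\E\,e(k\beta+p\tau)=0$ unless $|k|<n$ and $|p|<h$. In the two lemmas $n$ is large and $t$ does not depend on $(\beta,\tau)$.

We have $M_l=D_{l+1}^{-1}A_lD_l$, where $D_l=\operatorname{diag}(e(-\phi_l),1)$ and
\[
A_l=\frac1{\rho_l}\begin{pmatrix}1&a_le(-\phi_l)\\a_le(\phi_l)&1\end{pmatrix}.
\]
A {\it block} is an interval $J\subset[n,\infty)$ of $D\le n$ integers, where $D$ is a power of $2$. Let $A_J$ be the ordered product of the $A_l$ over $J$, and put
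\[
S_J=\sum_{l\in J}l^{-1/2}e(\phi_l),\qquad \sigma_J=\sum_{l\in J}l^{-1},\qquad V_J=\sum_{J'}|S_{J'}|^2 .
\]
The last sum runs over $J$ and all its dyadic subintervals. We call $J$ {\it good} if $V_J\le\log^{-2}n$. An incomplete block is padded with identity matrices and zero terms. The following dyadic argument is in the spirit of \cite{CK}.

\begin{lemma}\label{block}
\begin{enumerate}
\item If $J$ is good, the products of the $A_l$ over initial segments of $J$ are bounded, uniformly for complex $t$ in any fixed disc.
\item For real $t$ and any block, $\log\|A_J\|\le C(|S_J|+V_J\log^3n)$.
\item For any $h\ge1$ we have $\E|S_J|^2=\sigma_J$ and $\E V_J^2\le Ch\,\sigma_J^2\log^2n$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $\delta_J$ be the norm of $A_J-I$ minus its term linear in $t$. The norm of that term is $|tS_J|$. For a single point, $\delta_J\le C|S_J|^2$. If $J',J''$ are the halves of $J$, then
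\[
\delta_J\le\delta_{J'}+\delta_{J''}+|t|^2(|S_{J'}|^2+|S_{J''}|^2)+\delta_{J'}^2+\delta_{J''}^2 .
\]
Hence $\delta_J\le C_1V_J+\sum\delta_{J'}^2$, summed over the proper dyadic subintervals. Since $\sum V_{J'}\le CV_J\log n$, induction gives $\delta_J\le2C_1V_J$ for good $J$. An initial segment is a union of $O(\log n)$ dyadic intervals, and the matrix of each is $I+O(1/\log n)$.

2. For good $J$ this follows from the bound on $\delta_J$. Otherwise the number of bad dyadic subintervals is at most $\log^2n\sum V_{J'}\le CV_J\log^3n$. The maximal good ones cover $J$ and are halves of bad ones, so we can apply 1 to them.

3. The first identity holds because $|l^3-l'^3|>n$ for $l\ne l'$. If $l_1+l_2=l_3+l_4$, then
\[
l_1^3+l_2^3-l_3^3-l_4^3=3(l_1+l_2)(l_3l_4-l_1l_2).
\]
This has modulus at least $6n$ unless $\{l_1,l_2\}=\{l_3,l_4\}$. Using $\cF_h^\circ\le h$ we get $\E|S_{J'}|^4\le2h\sigma_{J'}^2$. Minkowski's inequality completes the proof.
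\end{proof}

\begin{lemma}\label{var}
Let $h=\lfloor n^{1/40}\rfloor$ and $n<m\le hn$. Then
\[
\E\big(\log\|M_{n,m}\|-\mu\big)^2+\E(u-\mu)^2\le C\log n .
\]
\end{lemma}

\begin{proof}
Since $\tau_0$ is arbitrary, Lemma \ref{damp}.1 reduces the second term to the first. Start \eqref{rec} from $w_n=\pm1$, $Q_n=1$. Then $|w_l|=1$ for all $l$, and
\[
\log|Q_m|=\mu+\sum_{l=n}^{m-1}\Re X_l,\qquad X_l=\log(1+a_lw_l).
\]
The larger of the two values of $|Q_m|$ is within a factor $\sqrt2$ of $\|M_{n,m}\|$. So it suffices to bound $\E(\sum\Re X_l)^2$.

Cut $[n,m)$ into blocks of length $D\asymp n/h^2$. Since $|P_l|=|Q_l|$, we have $|\sum_{l\in J}\Re X_l|\le\log\|A_J\|+C\sigma_J$. By Lemma \ref{block},
\[
\E\Big(\sum_{l\in J}\Re X_l\Big)^2\le C(\sigma_J+h\sigma_J^2\log^8n)\le C\sigma_J ,
\]
and $\sum_J\sigma_J\le C\log n$. We treat separately the first block, the remaining even blocks and the odd blocks. It then remains to prove
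\begin{equation}\label{far}
\sum_{l\ge n+D}\ \sum_{j>l+D}\big(|\E X_lX_j|+|\E\overline{X_l}X_j|\big)\le C .
\end{equation}

A monomial $\prod z_i^{\nu_i}$ equals $e(k\beta+p\tau)$, with degree $p=\sum\nu_i$ and frequency $k=\sum\nu_is_i$. If $p\ge1$, then $k>n$ and its mean is zero. Hence $\E X_lX_j=0$.

Write $X_j=\sum_{\alpha\ge0}C_\alpha w_l^\alpha$, where the $C_\alpha$ are power series in $z_l,\dots,z_{j-1}$. All series converge absolutely, because the functions are analytic near the closed polydisc. By \eqref{rec}, each monomial of $C_\alpha$ contains $z_{j-1}$. If it contains $z_i$, it contains all of $z_i,\dots,z_{j-1}$. If $\alpha\ge1$, it contains all of $z_l,\dots,z_{j-1}$.

As $|w_l|=1$, the product $\overline{X_l}X_j$ is a combination of the terms $C_\alpha w_l^{\alpha-\alpha'}$ with $\alpha'\ge1$. Those with $\alpha\ge\alpha'$ have mean zero. In the others, a monomial $(p,k)$ of $C_\alpha$ multiplies the conjugate of a monomial $(p',k')$ of $w_l^{\alpha'-\alpha}$, and $k'\le s_lp'$. The mean vanishes unless $|p-p'|<h$ and $|k-k'|<n$. In that case the exponents of the first monomial satisfy
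\[
6n\sum_i\nu_i(i-l)\le\sum_i\nu_i(s_i-s_l)=k-s_lp\le s_lh+n\le Cn^2h^3 .
\]
So it has at most $d=Ch^5$ factors with $i\ge l+D/2$. Since $d$ is much smaller than $D$, it has no other factors, and $\alpha=0$. Let $X_{j,p}$ be the part of $X_j$ of degree $p$. We have shown that
\[
\E\overline{X_l}X_j=\sum_{1\le p\le d}\ \sum_{1\le p'\le d+h}\E\,\overline{X_{l,p'}}X_{j,p}.
\]

The polynomial $X_{j,p}$ is unchanged if we restart the recursion from $w_{j-p}=0$. After this restart $|w_j|\le p\max a_i$ on the polydisc, so $|X_{j,p}|\le Cp/n$. Its frequencies lie within $Cp^2m$ of $ps_j$. The same bounds hold for $X_{l,p'}$. The numbers $s_j$ are at least $6n$ apart, so for given $l,p,p'$ only $O(d^2h)$ values of $j$ contribute. The sum \eqref{far} is therefore at most
\[
Cm\cdot d^2\cdot d^2h\cdot(d/n)^2\le Ch^{32}/n\le C.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T3}]
Put $n_0=N$, $n_{j+1}=\lfloor n_j^{1+\eta}\rfloor$ and $L_j=\log n_j$. Fix $j$, and let $n=n_j$, $m=n_{j+2}$ and $h=\lfloor n^{1/40}\rfloor$. For small $\eta$ we have $m\le hn$.

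Divide $\cI\times\cJ$ into equal cells, with sides in $[\frac1{2n},\frac1n]$ and $[\frac1{2h},\frac1h]$. Consider a column of cells with central abscissa $\beta_0$. Since $Yn^{-1/3}\le\frac1{2h}$, the oscillation of $\lambda_*$ on an inner cell is bounded by the increment of the monotone function $\lambda_*(\beta_0,\cdot)$ over three consecutive cells. So this oscillation is at most $h^{-1/2}$, except on cells of total measure $C|\cI|h^{-1/2}$. We discard those cells.

On each remaining cell choose a constant $t_0$ with $|\sqrt\kappa-t_0|\le Ch^{-1/2}$, and let $M^0_l$ be the corresponding matrices. Normalized Lebesgue measure on the cell is bounded by $C$ times the measure defining $\E$. By Lemma \ref{var}, outside a fraction $C\eta^{-4}/L_j$ of the cell,
\begin{equation}\label{frozen}
\Big|\log\|M^0_{n,m'}\|-\frac{t_0^2}2\log\frac{m'}n\Big|\le\eta^2L_j\quad(m'=n_{j+1},\,n_{j+2}),\qquad u\le C\eta L_j .
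\end{equation}

Next cut $[n,m)$ into blocks of length $\asymp n^{1-\eta}$. By Lemma \ref{block}.3 with $h=1$, all of them are good outside a set of measure $C|\cI|n^{-\eta}\log^7n$. Lemmas \ref{damp}.2 and \ref{block}.1 then give $\max_{l\le m}\|M^0_{n,l}\|\le n^{C\eta}$. By Cauchy's estimate, replacing $t_0$ by $\sqrt\kappa$ changes the product over an initial segment of a block by $O(h^{-1/2})$. There are at most $n^{5\eta}$ blocks. Variation of constants, used first for this replacement and then for the error in Lemma \ref{red}.1, yields
\[
T_{n,l}=M^0_{n,l}\big(I+O(n^{C\eta}h^{-1/2}+n^{C\eta-1/8})\big),\qquad n\le l\le m .
\]

The discarded sets, summed over $j$, have measure at most $C_\eta|\cI||\cJ|/\log N$. Outside them the matrices $B_j=T_{n_j,n_{j+1}}$ satisfy, for all $j$,
\begin{equation}\label{AP}
\begin{gathered}
\Big|\log\|B_j\|-\frac\kappa2(L_{j+1}-L_j)\Big|\le2\eta^2L_j,\qquad
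\max_{n_j\le l\le n_{j+1}}\|T_{n_j,l}\|\le n_j^{C\eta},\\
\|B_{j+1}B_j\|\ge e^{-7\eta^2L_j}\|B_{j+1}\|\,\|B_j\| .
\end{gathered}
\end{equation}

We conclude by the avalanche argument of \cite{GS}. Let $f_0$ be a unit vector most expanded by $B_0$, and put $f_{j+1}=B_jf_j$. We claim that
\[
|f_{j+1}|\ge e^{-8\eta^2L_j}\|B_j\|\,|f_j| .
\]
Assume this for $j$. Let $s=\|B_j\|\ge e^{c\eta L_j}$, and let $v$ be the unit left singular vector of $B_j$ for $s$. By \eqref{AP},
\[
|B_{j+1}v|\ge(e^{-7\eta^2L_j}-s^{-2})\|B_{j+1}\|.
\]
The component of $f_{j+1}$ orthogonal to $v$ has length at most $s^{-2}e^{8\eta^2L_j}|f_{j+1}|$. The claim for $j+1$ follows. Since $\sum_{i\le j}L_i\le CL_j/\eta$, we obtain
\[
\log|f_j|=\tfrac\kappa2(L_j-L_0)+O(\eta L_j).
\]

Let $\tilde f_j$ be the orbit of a unit vector orthogonal to $f_0$. Write $\tilde f_j=b_jf_j+f_j^\perp$ with $f_j^\perp\perp f_j$. Then $|f_j^\perp|=1/|f_j|$ and $|b_{j+1}-b_j|\le e^{8\eta^2L_j}|f_j|^{-2}$. These bounds decrease at least geometrically, so $b_j$ has a limit $b$, and
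\[
|f_j|^{-1}\le|\tilde f_j-bf_j|\le Ce^{8\eta^2L_j}|f_j|^{-1}.
\]
Together with \eqref{AP} this gives a solution satisfying \eqref{LLN}. Any two solutions with $c_l\to0$ have zero Wronskian. So this solution is a multiple of a real one and does not depend on $\eta$ or $N$. Letting $N\to\infty$ and then $\eta\to0$, we get $|c_l|=l^{-\kappa/2+o(1)}$ almost everywhere. By Lemma \ref{red}.2 this is \eqref{decay}.
\end{proof}

\section{Absence of eigenvalues}

Eigenvalues could lie in the exceptional set of Theorem \ref{T3}, so excluding them needs a separate argument.

\begin{theorem}\label{T4}
Fix $\lambda$. For almost every $\beta$ with $\kappa<1$ the operator $H$ has no eigenvalues.
\end{theorem}

Let $H_0$ be the periodic operator with $F=0$. It is semibounded, with form domain $H^1(\R)$. Put $B=3\pi^{-2}(H_0-\lambda)$, so that $(\lambda-H)/F=x-\beta B$ on the core. Let
\[
B_n=\min(B,n^2),\qquad L_{\beta,n}=x-\beta B_n,\quad\beta\in\R .
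\]
For large $n$ we have $\|B_n\|\le n^2$. For a unit vector $\psi_0$, let $\nu_{\beta,n}$ be its spectral measure with respect to $L_{\beta,n}$.

\begin{lemma}\label{mean}
For all $\beta_0$, $t$ and $m>n$,
\[
\int_\R\cF_n(\beta-\beta_0)\int u(t;\beta,\tau)\,\nu_{\beta,n}(d\tau)\,d\beta=\mu .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{damp}.1 it suffices to show that the integral of $e(k\beta+p\tau)$ vanishes when $p\ge1$ and $k\ge s_np$. The function
\[
\beta\mapsto\int e(p\tau)\,\nu_{\beta,n}(d\tau)=\langle e^{2\pi ip(x-\beta B_n)}\psi_0,\psi_0\rangle
\]
is entire and bounded by $\exp(2\pi pn^2|\Im\beta|)$. The kernel $\cF_n$ has exponential type $2\pi n$. Since $k\ge3n^2p>n^2p+n$, moving the contour to $\Im\beta=+\infty$ gives zero.
\end{proof}

\begin{lemma}\label{atom}
Let $\psi$ be a normalized eigenfunction of $H$, and let $\tau_0$ correspond to its eigenvalue. Then for every $\ve>0$
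\[
\liminf_{n\to\infty}\nu_{\beta,n}\{\tau:|\tau-\tau_0|\le\ve/n\}\ge|\langle\psi,\psi_0\rangle|^2 .
\]
\end{lemma}

\begin{proof}
Take $\chi\in C_0^\infty(-1,1)$ with $\chi(0)=1$, and put $\chi_n=\chi(B/n^2)$. For $R=(B/n^2-z)^{-1}$ with $z$ bounded and nonreal,
\[
[x,R]=-\frac6{\pi^2n^2}R\,\partial_xR,\qquad \|\partial_xRy\|\le\frac{C\min(n\|y\|,\|y\|_{H^1})}{|\Im z|}.
\]
The Helffer--Sj\"ostrand formula \cite{Da} gives $\|[x,\chi_n]\|\le C/n$ and $\|[x,\chi_n]y\|\le Cn^{-2}\|y\|_{H^1}$. Hence $n[x,\chi_n]\to0$ strongly.

As $B_n\chi_n=B\chi_n$, we have
\[
L_{\beta,n}\chi_ny=\chi_nF^{-1}(\lambda-H)y+[x,\chi_n]y
\]
on the core, and by closure on the whole domain of $H$. Thus $\|(L_{\beta,n}-\tau_0)\chi_n\psi\|=o(1/n)$, while $\chi_n\psi\to\psi$. The spectral projections $\Pi_n$ of the interval in question therefore satisfy $\Pi_n\psi\to\psi$. Finally, $\|\Pi_n\psi_0\|\ge|\langle\Pi_n\psi,\psi_0\rangle|$.
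\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T4}]
Fix $K\ge2$, a small $\ve>0$ and a unit vector $\psi_0$. For real $r\ge r_0$ put $n=\lfloor r\rfloor$, $m=\lfloor Kr\rfloor$ and
\[
\Phi_r(\beta)=\int_{|\beta_0-\beta|\le n^{-3/4}}\cF_n(\beta-\beta_0)\int u\big(\sqrt{\kappa(\beta_0)};\beta,\tau\big)\,\nu_{\beta,n}(d\tau)\,d\beta_0 .
\]
Define
\[
\Phi(\beta)=\liminf_{R\to\infty,\ R\in\Z}\ \frac1{\log R}\int_{r_0}^R\Phi_r(\beta)\,\frac{dr}r .
\]
Since $u\ge0$, Lemma \ref{mean} gives
\[
\int_\cI\Phi_r\,d\beta\le\tfrac12\log K\int_\cI\kappa\,d\beta+o(1)
\]
for every interval $\cI$. By Fatou's lemma and Lebesgue's differentiation theorem,
\begin{equation}\label{upper}
\Phi(\beta)\le\frac\kappa2\log K\qquad\text{for almost every }\beta .
\end{equation}

Suppose that for some $\beta$ there is a normalized eigenfunction $\psi$ with $|\langle\psi,\psi_0\rangle|^2\ge1-\ve$. Let $T_l$ be the matrices of Lemma \ref{red} at its eigenvalue. For $|\beta_0-\beta|\le n^{-3/4}$ and $|\tau-\tau_0|\le c\ve/m$, the matrices $M_l$ entering $\Phi_r$ satisfy
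\[
\|T_l-M_l\|\le C(n^{-9/8}+n^{-5/4}+|\tau-\tau_0|)\le\ve/m
\]
if $r$ is large. By Lemmas \ref{damp}.3 and \ref{atom}, for large $r$,
\[
\Phi_r(\beta)\ge(1-C\ve)\log\|T_{n,m}\|-2\ge(1-C\ve)\big(\log|c_n|-\log|c_m|\big)-2 ,
\]
with $C$ absolute. Since $\sum|c_l|^2<\infty$, Jensen's inequality gives
\[
\int_{r_0}^R\big(\log|c_n|-\log|c_m|\big)\frac{dr}r=O(1)-\int_R^{KR}\log|c_{\lfloor r\rfloor}|\,\frac{dr}r\ge\frac12\log K\log R-O(1).
\]
Hence $\Phi(\beta)\ge\frac12(1-C\ve)\log K-2$.

Given $\kappa_0<1$, we can choose $\ve$ and $K$ so that this contradicts the inequality in \eqref{upper} whenever $\kappa\le\kappa_0$. So all such $\beta$ lie in a null set depending on $\psi_0$. It remains to let $\psi_0$ run through a countable dense set of unit vectors and to let $\kappa_0\uparrow1$.
\end{proof}

\section{Asymptotics of the phase near a rational field}

Fix $\beta_0=a/q>0$ and $\lambda_0>0$. The sequence $\gamma_l=e(\beta_0l^3+bl/q)$ has period $q$. By Parseval's identity we can choose $b\in\Z$ so that its mean $\gamma$ is nonzero.

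Let $n$ be a large multiple of $q$. We shall have $\beta-\beta_0=O(n^{-5/2})$, so for $l\le2n$ we may take the integers $k_l$ of Lemma \ref{red} to be those of $\beta_0$. For a real solution define $\vt_l$ modulo $2\pi$ by
\[
P_l/Q_l=\gamma_l\,e^{i\vt_l}\,\overline\gamma/|\gamma| .
\]
This angle determines the solution up to a real factor. Put $X=x_n$, $r^2=y^2+y'^2$ and $\Gamma=[\frac{3\pi}4,\frac{5\pi}4]$.

\begin{lemma}\label{seed}
There are an arbitrarily short interval $\Lambda=[\lambda_1,\lambda_2]$ around $\lambda_0$ and $c_0>0$ with the following property. For all large $n$ there are an integer $j$ and compact intervals
\[
\cI\subset\beta_0+O(n^{-5/2}),\qquad \cJ\subset\cJ'\subset b/q+O(n^{-1/2}),
\]
of length at least $cn^{-5/2}$, such that on $\cI\times\Lambda\times\cJ'$ the following hold.
\begin{enumerate}
\item Let $y\ne0$ be a real solution. If $\vt_n\in\Gamma+2\pi\Z$, then $\int_0^Xy^2\ge e^{c_0\sqrt n}\sup_{[X-2,X]}r^2$. Otherwise $\int_X^\infty y^2\ge e^{c_0\sqrt n}r(X)^2$.
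\item For $y_-$ there is a smooth branch of $\vt_n$ such that, for each $\omega\in\Gamma$, the equation $\vt_n=\omega+2\pi j$ has exactly one root $\tau=\hat\tau(\beta,\lambda,\omega)\in\cJ'$. It satisfies
\[
|\partial_\beta\hat\tau|+|\partial_\lambda\hat\tau|\le n^C,\qquad|\partial_\omega\hat\tau|\le n^Ce^{-c_0\sqrt n}.
\]
\item $\hat\tau(\beta,\lambda_1,\omega)<\min\cJ$ and $\hat\tau(\beta,\lambda_2,\omega)>\max\cJ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write
\[
\beta=\beta_0+\frac{\theta}{6\pi}n^{-5/2},\qquad\tau=\frac bq+\frac{\ve}{2\pi}n^{-1/2},\qquad \xi=\frac ln,
\]
with $\theta,\ve$ bounded. Put
\[
\delta(\xi)=\ve+\theta\xi^2,\qquad g(\xi)=2|\gamma|\sqrt{\kappa(\beta_0,\lambda)/\xi}.
\]
By Lemma \ref{red} and \eqref{rec}, for $l_0\le l\le2n$ we can choose the angles so that
\begin{align*}
\vt_{l+1}-\vt_l&=n^{-1/2}\delta(\xi)-2a_l\Im(P_l/Q_l)+O(l^{-1}),\\
\log|Q_{l+1}/Q_l|&=a_l\Re(P_l/Q_l)+O(l^{-1}).
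\end{align*}
For $y_-$, a smooth choice of $\vt_{l_0}$ then determines a smooth branch of $\vt_n$. Summing over a period we obtain, for $\xi$ bounded away from $0$,
\begin{equation}\label{avg}
\begin{aligned}
\vt_{l+q}-\vt_l&=qn^{-1/2}(\delta-g\sin\vt_l)+O(n^{-1}),\\
\log|Q_{l+q}/Q_l|&=\tfrac q2n^{-1/2}g\cos\vt_l+O(n^{-1}).
\end{aligned}
\end{equation}
We work near the base point $(\theta,\lambda,\ve)=(-\Omega,\lambda_0,\Omega)$. Here $\Omega$ is so large that $\delta(\frac12)>g(\frac12)$. At the base point $\delta(1)=0$. So in a small neighbourhood of it we have $\delta>-g$ on $(0,1]$, and $|\delta|\le g/10$ on a fixed interval $|\xi-1|\le s$.

On this interval the $q$-step map of angles is an orientation-preserving homeomorphism. By \eqref{avg} it moves both ends of $\Gamma$ outwards. If $\vt_n\in\Gamma$ modulo $2\pi$, the same therefore holds at every earlier multiple of $q$ in the interval. There $|Q_l|$ decreases, by a total factor $e^{-c\sqrt n}$. If $\vt_n\notin\Gamma$ modulo $2\pi$, the angle enters $[-\frac\pi4,\frac\pi4]$ after $O(\sqrt n)$ steps and stays there. Then $|Q_l|$ grows by a factor $e^{c\sqrt n}$. With Lemma \ref{red}.2 this proves 1.

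We claim that for $y_-$, uniformly in the neighbourhood,
\begin{equation}\label{rot}
\vt_n=\sqrt n\,(\cR+o(1)),\qquad \cR(\theta,\lambda,\ve)=\int_0^1\sqrt{(\delta^2-g^2)_+}\,d\xi .
\end{equation}
The steps $l\le\xi_0n$ contribute $O(\sqrt{\xi_0n})$. Divide the other steps into groups of about $T\sqrt n$. On each group, \eqref{avg} approximates, as $n\to\infty$, the time-$T$ flow of $\dot\vt=\delta-g\sin\vt$ with frozen coefficients. That flow advances $\vt$ by $T\sqrt{(\delta^2-g^2)_+}$, up to an error of at most $2\pi$. Letting $n\to\infty$, then $T\to\infty$, then $\xi_0\to0$, we get \eqref{rot}.

The function $\cR$ is continuous, strictly increasing in $\ve$ and strictly decreasing in $\lambda$. Let $\cR_0$ be its value at the base point. In the rescaled variables choose successively $\cJ'$, then $\Lambda$, then $\cI$ and $\cJ$, all small and centred at the base point, so that:
\begin{itemize}
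\item $\cR<\cR_0$ at the lower end of $\cJ'$ and $\cR>\cR_0$ at its upper end;
\item on $\cI\times\cJ$ we have $\cR>\cR_0$ for $\lambda=\lambda_1$ and $\cR<\cR_0$ for $\lambda=\lambda_2$.
\end{itemize}
With $j=\lfloor\sqrt n\,\cR_0/2\pi\rfloor$, the equation in 2 has a root by \eqref{rot}.

Write $y_-=r\sin\varphi$ and $y_-'=r\cos\varphi$ at $X$. The Wronskian identity gives
\[
r^2\partial_E\varphi=\int_{-\infty}^Xy_-^2,\qquad r^2\partial_F\varphi=\int_{-\infty}^Xxy_-^2,\qquad r^2\partial_\lambda\varphi=-\sum_{k<X}y_-(k)^2 .
\]
Multiplying \eqref{eq} by $y_-$ and using the Sobolev inequality and Lemma \ref{red}.2, we get
\begin{equation}\label{energy}
\int_{-\infty}^X\big(y_-'^2+|x|y_-^2\big)+\sum_{k<X}y_-(k)^2\le Cn^2\int_{-\infty}^Xy_-^2 .
\end{equation}
By Lemma \ref{red}, $\vt_n$ is a function of $\varphi$ and the parameters, with derivatives $O(n^C)$. Its $\varphi$-derivative has constant sign and modulus at least $n^{-C}$. By 1, at every root $\partial_\tau\vt_n$ therefore has the same sign, and
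\[
|\partial_\tau\vt_n|\ge n^{-C}e^{c_0\sqrt n},\qquad|\partial_\beta\vt_n|+|\partial_\lambda\vt_n|\le n^C|\partial_\tau\vt_n| .
\]
So the root is unique and $\vt_n$ crosses the level upwards. The implicit function theorem gives 2, and the choice of $\cJ$ gives 3.
\end{proof}

\section{The proof of Theorem \ref{T1}}

Let an open set be given as in Theorem \ref{T1}.ii. Choose $(\beta_0,\lambda_0)$ in it with $\beta_0$ rational. Apply Lemma \ref{seed} with $\Lambda$ so short and $n$ so large that $\cI\times\Lambda$ lies in the set and $\kappa\ge\kappa_1>1$ on it. Put
\[
A=e^{c_0\sqrt n/2},\qquad N=\lfloor e^{n^{1/4}}\rfloor .
\]
Fix $C_1>0$. Call $(\beta,\lambda)$ {\it resonant} if, for some $\tau\in\cJ'$, the solution $y_-$ has $\vt_n\in\Gamma+2\pi\Z$ and there is a real solution $y_+\neq0$ with
\begin{equation}\label{res}
\sum_{l\ge N}|c_l|^2\le N^{C_1}|c_N|^2,\qquad\int_X^\infty y_+^2\ge A\,r(X)^2 .
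\end{equation}

\begin{lemma}\label{weg}
For large $n$ the resonant pairs lie in a Borel set $\mathcal W$ of measure at most $e^{-c\sqrt n}$.
\end{lemma}

\begin{proof}
Fix $\lambda$. Let $H_-$ and $H_+$ be the Dirichlet restrictions of $H$ to $(-e^n,X-1)$ and $(X,e^n)$. Then
\[
H_+\otimes1-1\otimes H_-=\mathcal A-F\mathcal D ,
\]
where $\mathcal A$ does not depend on $F$, and $\mathcal D=x_+-x_-\ge1$ is bounded.

We use spectral averaging, as in \cite{CH}. For a unit vector $\varphi$ and $\ve>0$, the function $F\mapsto\langle(\mathcal A-F\mathcal D-i\ve)^{-1}\varphi,\varphi\rangle$ is Herglotz and bounded by $1/\Im F$. The integral of its imaginary part over $\R$ is thus at most $\pi$, and
\begin{equation}\label{sa}
\int_\R\big\|\mathbf 1_{[-\ve,\ve]}(\mathcal A-F\mathcal D)\varphi\big\|^2dF\le2\pi\ve .
\end{equation}

At a resonant pair, normalize $y_-$ in $L^2(-\infty,X)$ and $y_+$ in $L^2(X,\infty)$. Cut them off smoothly, on unit intervals at the inner ends and on intervals of length $e^n/2$ at the outer ends. Call the results $f_\pm$. By Lemma \ref{seed}.1, \eqref{energy}, \eqref{res} and Lemma \ref{red}.2, we have $\|(H_\pm-E)f_\pm\|\le e^{-c\sqrt n}$. So $f=f_+\otimes f_-$ satisfies $\|f\|\le1$ and
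\[
\|(\mathcal A-F\mathcal D)f\|\le2e^{-c\sqrt n}.
\]

By \eqref{energy} and \eqref{res}, each of $f_\pm$ has norm at least $N^{-C}$ on a fixed interval of length at most $CN^2$. Its derivative has norm at most $CN$ there. Hence one of its first $N^C$ cosine coefficients on that interval has modulus at least $N^{-C}$. Thus $|\langle f,\varphi\rangle|\ge\delta=N^{-C}$ for one of $N^C$ unit vectors $\varphi$ that do not depend on the parameters.

For this $\varphi$ and $\ve=4e^{-c\sqrt n}/\delta$, the integrand in \eqref{sa} is at least $\delta^2/4$. The set of $F$ where this happens for some $\varphi$ has measure at most $N^Ce^{-c\sqrt n}$. Since $\log N=o(\sqrt n)$, integration in $\lambda$ finishes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T1}.ii]
{\it Step 1: the right boundary condition.} Let $\cG$ be the set of points of $\cI\times\Lambda\times\cJ'$ at which some real solution $y$ satisfies
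\[
r(X)=1,\qquad\int_X^\infty y^2\le A .
\]
This set is closed, and the solution is unique up to sign. By Lemma \ref{seed}.1 its angle $\vt_n$ has a representative $\Theta\in\Gamma$.

Let $y,\tilde y$ correspond to two points of $\cG$, whose parameters differ by $\Delta F,\Delta\lambda,\Delta E$. By Lemma \ref{red}.2,
\[
\int_X^\infty(y^2+x^{-1}y'^2)+\sum_{k>X}y(k)^2\le CA,
\]
and the same holds for $\tilde y$. So for $L^2\ge X$ there is a point of $[L^2,2L^2]$ at which $|y\tilde y'-y'\tilde y|\le CA/L$. Integrating the derivative of the Wronskian back to $X$ gives
\[
|y\tilde y'-y'\tilde y|(X)\le CA\big(L^{-1}+L^2|\Delta F|+|\Delta\lambda|+|\Delta E|\big).
\]
Take $L=X^{1/2}+|\Delta F|^{-1/3}$, or let $L\to\infty$ if $\Delta F=0$. We see that $\Theta$ is Lipschitz on $\cG$, with constant $n^CA$, for the metric $|\Delta\beta|^{1/3}+|\Delta\lambda|+|\Delta\tau|$. By McShane's formula and truncation, it extends to a function $\Theta:\cI\times\Lambda\times\cJ'\to\Gamma$ with the same constant. If $\cG$ is empty, take $\Theta=\pi$.

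{\it Step 2: the matching surface.} Since $n^CAe^{-c_0\sqrt n}\to0$, Lemma \ref{seed}.2 shows that the map
\[
\tau\mapsto\hat\tau\big(\beta,\lambda,\Theta(\beta,\lambda,\tau)\big)
\]
is a contraction of $\cJ'$. Its fixed point $\tau_*(\beta,\lambda)$ satisfies
\begin{equation}\label{hol}
|\tau_*(\beta,\lambda)-\tau_*(\beta',\lambda')|\le Y\big(|\beta-\beta'|^{1/3}+|\lambda-\lambda'|\big),\qquad Y=n^C .
\end{equation}
If $(\beta,\lambda,\tau_*)\in\cG$, then $y_-$ has the same angle at $X$ as a solution that is square integrable at $+\infty$. In that case $y_-$ is an eigenfunction of $H$.

For $(\beta,\tau)\in\cI\times\cJ$ put
\[
\lambda_*(\beta,\tau)=\min\{\lambda\in\Lambda:\tau_*(\beta,\lambda)\ge\tau\}.
\]
By Lemma \ref{seed}.3 we have $\tau_*(\beta,\lambda_*)=\tau$. By \eqref{hol}, $\lambda_*$ is admissible.

{\it Step 3: much of the surface lies in $\cG$.} Fix $\eta$ so small that \eqref{LLN} and $\kappa\ge\kappa_1$ imply the first inequality in \eqref{res} for some $C_1$. For large $n$, Theorem \ref{T3} applies, because $N$ exceeds every fixed power of $n$. So outside a fraction $o(1)$ of $\cI\times\cJ$, the point $(\beta,\lambda_*,\tau)$ has a real solution $y_+$ satisfying that inequality and \eqref{decay}.

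If such a point is not in $\cG$, then $y_+$ also satisfies the second inequality in \eqref{res}. Then $(\beta,\lambda_*)$ is resonant, and $(\beta,\tau)$ lies in the image of $\mathcal W$ under the map $(\beta,\lambda)\mapsto(\beta,\tau_*(\beta,\lambda))$. By \eqref{hol} this map increases measure by a factor at most $Y$. By Lemma \ref{weg} the image has measure $o(|\cI||\cJ|)$.

Let $\mathcal E$ be the Borel set of pairs $(\beta,\lambda)$ for which $(\beta,\lambda,\tau_*)\in\cG$ and the corresponding solution satisfies \eqref{decay}. We have shown that its image covers at least half of $\cI\times\cJ$. Hence
\[
|\mathcal E|\ge\frac{|\cI||\cJ|}{2Y}>0.
\]
On $\mathcal E$ the operator $H$ has an eigenfunction with the asymptotics \eqref{decay}. Its translates give the ladder.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{P1} and Theorem \ref{T1}.i]
Apply Theorem \ref{T3} with constant $\lambda_*$. For almost every $F$ there is a null set $Z$ of energies such that, for $E\notin Z$, some solution $y_+$ has $|c_l|=l^{-\kappa/2+o(1)}$. By constancy of the Wronskian, every independent solution has $|c_l|\ge l^{\kappa/2-o(1)}$. So $y_+$ is subordinate at $+\infty$, meaning that $\int_0^xy_+^2=o(\int_0^xy^2)$ for every independent $y$. If $\kappa>1$, it is square integrable there. None of this depends on $\alpha$.

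We use two facts of subordinacy theory \cite{GP,G}; for point interactions see \cite{SS,FL}. The absolutely continuous part of the spectral measure vanishes on the set of energies having a subordinate solution at each end. The singular part is carried by the energies at which one solution is subordinate at both ends. Since $y_-$ exists for all $E$, the operator $H+\alpha\delta$ has no absolutely continuous spectrum. Combined with Theorem \ref{T4}, this proves Theorem \ref{T1}.i.

Let $\mu_\alpha$ be the measure representing the Green function
\[
G_\alpha(0,0;z)=\frac{G_0(0,0;z)}{1+\alpha G_0(0,0;z)}.
\]
Off the discrete set of energies where $y_-(0)=0$, it is a maximal spectral measure of $H+\alpha\delta$. The averaging formula $\int\mu_\alpha(Z)\,d\alpha=|Z|$ of \cite{SW} gives $\mu_\alpha(Z)=0$ for almost every $\alpha$. If $\kappa>1$, then at $\mu_\alpha$-almost every energy the solution subordinate at both ends is square integrable. So the spectrum is pure point; this last argument is the one used in \cite{KLS}.
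\end{proof}

\section{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}

\begin{proof}[\bf Proof of Lemma \ref{red}]
{\it The Airy representation.} For large $x$ put
\begin{gather*}
p_0=(Fx+E)^{1/2},\qquad p=(Fx+E-\lambda)^{1/2},\\
\varphi=\frac{4p^3}{3F},\qquad\sigma=\frac{2(p_0^3-p^3)}{3F},\qquad v=\frac\lambda{2p}\,e^{i\varphi}.
\end{gather*}
The function $\zeta=\pi^{1/2}F^{-1/6}(\mathrm{Bi}+i\mathrm{Ai})(-F^{-2/3}p_0^2)$ solves the equation without the comb. By \cite{AS}, $\Im(\zeta'\overline\zeta)=1$ and
\[
\zeta=p_0^{-1/2}e^{i(2p_0^3/(3F)+\pi/4)}\big(1+O(x^{-3/2})\big),\qquad\zeta'=ip_0\zeta\big(1+O(x^{-3/2})\big).
\]
Write a real solution on $(k-1,k)$ as $y=2\Re(\gamma_k\zeta)$. The jump condition reads
\[
\gamma_{k+1}=\gamma_k-\tfrac{i\lambda}2\big(|\zeta(k)|^2\gamma_k+\overline{\zeta(k)}^{\,2}\,\overline{\gamma_k}\big).
\]
Put $\gamma_k=ie^{-i\sigma(k-1/2)}b_k$. We have $\sigma'=\lambda/(2p)+O(x^{-3/2})$ and $\sigma''=O(x^{-3/2})$, so this substitution removes the mean of the comb. The vector $(b_k,\overline{b_k})^\top$ is then propagated by a matrix in $SU(1,1)$ of the form
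\[
(1+|v_k|^2)^{1/2}\big(I+\cN_k+O(k^{-3/2})\big),\qquad\cN_k=\begin{pmatrix}0&\overline{v_k}\\v_k&0\end{pmatrix},\quad v_k=v(k).
\]
The interval $I_l$ contains $O(l)$ integers, and $|v_k|\asymp1/l$ on it. So all partial products over $I_l$ are bounded. This will give statement 2. The terms $O(k^{-3/2})$ contribute $O(l^{-2})$ to the full product $\mathcal T$ over $I_l$.

{\it The primitive.} Let $\xi\in I_l$ be the point where $p=\pi l$, and put $d(x)=|x-\xi|$. Define
\[
\Omega(x)=\varphi(x+1)-\varphi(x),\qquad h=(e^{i\Omega}-1)^{-1},\qquad G=vh .
\]
On $I_l$ we have $\Omega=2p+O(1/l)$ and $|p-\pi l|\asymp d/l$. Hence $|h^{(j)}|\le Cld^{-1-j}$ and $|G|\le C/d$ for $d\ge\sqrt l$.

Suppose that $[k',k'']$ lies at distance $d_0\ge\sqrt l$ from $\xi$, and that $|f^{(j)}|\le Cd^{-j}$ for $j\le2$. Use the identity $e^{i\varphi(k)}=h(k)(e^{i\varphi(k+1)}-e^{i\varphi(k)})$ to sum by parts twice. After the first summation the amplitude and its derivative are $O(d^{-2})$ and $O(d^{-3})$. The second summation then gives
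\begin{equation}\label{abel}
\sum_{k'\le k<k''}f(k)v_k=f(k'')G(k'')-f(k')G(k')+O(ld_0^{-3}).
\end{equation}

On the left of $\xi$, the sums $S_k=\sum_{k_l\le j<k}\cN_j$ are therefore $O((d(k)+\sqrt l)^{-1})$. Write the partial products of the matrices $I+\cN_k$ as $(I+S_k)W_k$, as in \cite{HL}. Then
\[
W_{k+1}=\big(I+(I+S_{k+1})^{-1}\cN_kS_k\big)W_k,\qquad\sum_k\|\cN_kS_k\|\le Cl^{-1}\log l .
\]
So the product over the left half of $I_l$ equals its expansion to second order, up to $O(l^{-3/2}\log l)$. By transposition the same holds on the right half. Thus $\mathcal T_{11}=1+O(l^{-1}\log l)$ and
\begin{equation}\label{second}
\mathcal T_{21}=\sum_kv_k+O(l^{-3/2}\log l),\qquad
\Im\mathcal T_{11}=\Im\sum_{j<k}\overline{v_k}v_j+O(l^{-3/2}\log l).
\end{equation}

{\it The single sum.} Let $\chi$ be a smooth function of $s=p-\pi l$, supported in $|s|<1$ and equal to $1$ for $|s|\le\frac12$. Put $G_l=G(k_l)=O(1/l)$. By \eqref{abel},
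\[
\sum(1-\chi)v_k=G_{l+1}-G_l+O(l^{-2}).
\]
Apply Poisson summation to $\sum\chi v_k$. The terms with frequency different from $l$ are nonstationary and contribute $O(l^{-2})$. The remaining term is
\[
\frac\lambda F\,e(-\phi_l)\int\chi(s)\,e^{i(2\pi ls^2+4s^3/3)/F}ds=\frac{\lambda e^{i\pi/4}}{\sqrt{2Fl}}\,e(-\phi_l)+O(l^{-3/2}).
\]

{\it The double sum.} Let $\hat k$ be the integer nearest to $\xi$, and put $k^*=2\hat k-k$ and $D=l^{5/8}$. Divide the indices into the central zone $|k-\hat k|\le D$ and two outer zones. The sum of the $v_k$ is $O(l^{-1/2})$ over the central zone and $O(1/D)$ over each outer zone. So pairs from different zones contribute $O(l^{-9/8})$.

In the central zone $|v_k-v_{k^*}|\le CD/l^2$. Replacing every $v_k$ by $v_{k^*}$ conjugates the double sum. Its imaginary part is therefore $O(D^3/l^3)=O(l^{-9/8})$.

In the outer zones apply \eqref{abel} to the inner sum. On the left this is the sum over $j$, and on the right the sum over $k$. The two zones together contribute
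\[
\sum_{|k-\hat k|>D}|v_k|^2\Im h(k)+O(D^{-2}),\qquad\Im h=-\tfrac12\cot(\Omega/2).
\]
Since $\Omega(k)+\Omega(k^*)=4\pi l+O(1/l)$, the terms $k$ and $k^*$ cancel up to $O(l^{-1}d(k)^{-2})$. There remain $O(1)$ unpaired terms, each of size $O(l^{-2})$. Thus $\Im\mathcal T_{11}=O(l^{-9/8})$.

Now $|\mathcal T_{11}|^2=1+|\mathcal T_{21}|^2$, so \eqref{second} becomes
\begin{gather*}
\mathcal T_{11}=\rho_l^{-1}+O(l^{-9/8}),\\
\mathcal T_{21}=e^{i\pi/4}(\sign\lambda)\,a_le(-\phi_l)+G_{l+1}-G_l+O(l^{-9/8}),
\end{gather*}
with $t=\sqrt\kappa$. Choose $\nu$ with $\nu^2=e^{i\pi/4}\sign\lambda$. For real solutions set
\[
Q_l=\nu\,\frac{b_{k_l}-\overline{G_l}\;\overline{b_{k_l}}}{(1-|G_l|^2)^{1/2}},\qquad P_l=e(\phi_l)\overline{Q_l},
\]
and extend by linearity. The terms $G_l$ cancel, and $Q_{l+1}=\rho_l^{-1}(Q_l+a_lP_l)+O(l^{-9/8})|Q_l|$. This gives statement 1. The other assertions follow from the explicit formulas.
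\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{damp}]
Let $r=e^{-1/m}$. Let $w_l'$ be the right side of the first formula in \eqref{rec}, so that the damped recursion is $w_{l+1}=rw_l'$. Put $q_l=|w'_l|$. From $(1-q_l^2)|1+a_lw_l|^2=\rho_l^2(1-|w_l|^2)$ we get
\begin{equation}\label{uid}
u=\frac12\sum_{l=n}^{m-1}\log\frac{1-r^2q_l^2}{1-q_l^2}-\frac12\log(1-|w_m|^2)\ge0 .
\end{equation}
Also $u-\mu=\Re\sum\log(1+a_lw_l)$. This sum is analytic near the closed polydisc and vanishes at its centre. Damping amounts to replacing $\tau$ by $\tau+i/(2\pi m)$. Without damping, $|Q_m|^2-|P_m|^2=1$ and $\|M_{n,m}\|=|P_m|+|Q_m|$. This proves 1.

Put $\Delta_l=\artanh q_l-\artanh(rq_l)$. Since $\artanh q=\log(1+q)-\frac12\log(1-q^2)$, formula \eqref{uid} gives
\[
\sum\Delta_l+\artanh|w_m|\le u+2 .
\]
Let
\[
U(w)=(1-|w|^2)^{-1/2}\begin{pmatrix}1&w\\\overline w&1\end{pmatrix},\qquad\|U(w)^{\pm1}\|=e^{\artanh|w|}.
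\]
The matrix $U(w_l')^{-1}M_lU(w_l)$ preserves the form $|Q|^2-|P|^2$ and the line $P=0$, so it is unitary. Hence $\|U(w_{l+1})^{-1}M_lU(w_l)\|=e^{\Delta_l}$. Moreover,
\[
2\Delta_l\ge\log\frac{1-rq_l}{1-q_l}\ge\frac{q_l(1-r)}{1-rq_l},\qquad\text{so}\qquad\frac{1-r}{1-|w_{l+1}|}\le1-r+2\Delta_l .
\]
It follows that $\sum_{l=n}^m\|U(w_l)\|^2\le Cm(u+2)$. As $\|M_{n,l}\|\le e^{u+2}\|U(w_l)\|$, we obtain 2.

For 3, write $M'_l=M_l(I+\mathcal E_l)$ with $\|\mathcal E_l\|\le2\ve/m$, and insert the factors $U(w_l)$. This gives
\[
\log\|M'_{n,m}\|\le u+2+\sum_l\|\mathcal E_l\|\,\|U(w_l)\|^2\le(1+C\ve)(u+2).\qedhere
\]
\end{proof}

\end{document}
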